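# Kawamata's relative freeness conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kawamata's relative version of Fujita's freeness conjecture in every dimension, in its sharp local form, and extend it to the separation of finitely many points. We deduce the Popa–Schnell conjecture for surjective morphisms at all regular values and outside a subset of codimension two. We also show that it fails in codimension two, so Kawamata's normal crossing hypothesis cannot be dropped.

## 1. Introduction

We work over $\mathbb C$. Throughout, $f:Y\to X$ is a surjective morphism of smooth projective varieties, $n=\dim X\ge1$, and $H$ is an ample Cartier divisor on $X$. Subvarieties are irreducible. "Normal crossing" means simple normal crossing, as in the proofs of [Ka].

For $f$ smooth outside a normal crossing divisor, Kawamata conjectured the following [Ka, Conjectures 1.3 and 1.4].

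* **(K1)** $R^qf_*\omega_Y\otimes\mathcal O(mH)$ is globally generated if $m\ge n+1$, or if $m=n$ and $H^n\ge2$.
* **(K2)** Let $L$ be a nef and big line bundle with $L^n>n^n$ and $L^d\cdot Z\ge n^d$ for all $d$-dimensional subvarieties $Z\ni x$. Then $R^qf_*\omega_Y\otimes L$ is generated at $x$.

His main theorem is conditional on the existence of certain log canonical centers. It gives (K2) for $n\le3$ and (K1) for $n\le4$.

### Previous results

*The case $f=\mathrm{id}$.* Angehrn and Siu [AS] proved that $K_X+mH$ is free for $m$ quadratic in $n$. After improvements by Helmke, Heier and Ghidelli–Lacini, Han [Ha] reached $m\ge\lceil C_0n\rceil$ with $C_0=1.776\ldots$, and also obtained results on point separation. In October 2026 OpenAI announced a proof of Fujita's bound $m\ge n+1$ [OAI]. I have not had that text at hand and quote its statement from [Da].

*Higher direct images.* Kollár [Ko1] treated very ample $H$. For general $L$ and $n$, the best bound I know is quadratic. Shentu and Zhao [SZ], who also credit L. Wu, separate $r$ points when $L$ is ample and $L^d\cdot Z\ge(\frac12n(n+2r-1)+\kappa)^d$ for some $\kappa>0$ and all $Z$.

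*Pluricanonical direct images.* Popa and Schnell [PS] conjectured that $f_*\omega_Y^{\otimes k}\otimes\mathcal O(lH)$ is globally generated for $l\ge k(n+1)$, with no hypothesis on the discriminant. They proved this when $H$ is free. Deng, Dutta, Dutta–Murayama [DM] and Iwai [Iw] proved generic versions with quadratic bounds. Iwai's bound at regular values is $l\ge k(n+1)+n(n-1)/2$.

### New results

For a nonempty finite set $\Xi\subset X$ and a nef and big $\mathbb Q$-divisor $L$, consider the condition
$$L^n>|\Xi|\,n^n,\qquad L^d\cdot Z\ge|\Xi\cap Z|\,n^d\quad\text{for all subvarieties }Z\text{ of dimension }d\ge1.\tag{$*$}$$

Let $\Delta$ be a $\mathbb Q$-divisor on $Y$ with normal crossing support and coefficients in $[0,1)$. Call $(f,\Delta)$ *good at $x$* if $x$ has a Zariski neighbourhood $U$, with a normal crossing divisor $B\subset U$, such that $Y$ and all strata of $\Delta$ are smooth over $U\setminus B$.

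**Theorem A.** *Assume $(*)$, and let $(f,\Delta)$ be good at each point of $\Xi$. Let $M\sim_{\mathbb Q}K_Y+\Delta+f^*L$ be a Cartier divisor. Then for every $q\ge0$ the map*
$$H^0\big(X,R^qf_*\mathcal O_Y(M)\big)\to\bigoplus_{x\in\Xi}R^qf_*\mathcal O_Y(M)\otimes\mathbb C(x)$$
*is surjective.*

Taking $\Delta=0$ gives the following.

**Corollary B.** *(K1) and (K2) hold in every dimension. In the same setting, if $n,r\ge2$ and $m\ge rn$, then $R^qf_*\omega_Y\otimes\mathcal O(mH)$ separates any $r$ distinct points.*

Even for $f=\mathrm{id}$ this goes beyond the bound $m\ge n+1$. It includes the local criterion [Ka, Conjecture 1.2] and the case $m=n$, $H^n\ge2$. The strict inequality in $(*)$ is needed, as $\mathcal O_{\mathbb P^n}(n)$ shows.

**Theorem C.** *For any $f$, any $k\ge1$ and any $l\ge k(n+1)$, the locus where $f_*\omega_Y^{\otimes k}\otimes\mathcal O(lH)$ is not generated by global sections has codimension at least two and contains no regular value of $f$.*

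**Theorem D.** *For all $n\ge2$ and $l\ge1$ there are $f$ and $H$ such that $f_*\omega_Y\otimes\mathcal O(lH)$ is not globally generated. One can take $f$ generically finite, or with connected fibres. In particular, the Popa–Schnell conjecture is false.*

Locally, the direct image in Theorem A has generators $e_k$, each carrying its own klt boundary $\Delta_k$. A divisor adapted to one $\Delta_j$ need not control the other coordinates of a lifted section. So we do not use [Ka, Theorem 1.7], and instead treat all the boundaries at once.

**Theorem E.** *Assume $(*)$. Let $x_1,\dots,x_r\in\Xi$, with $r\ge1$ and repetitions allowed. Let $\Delta_k\ge0$ be $\mathbb Q$-divisors such that $(X,\Delta_k)$ is klt at $x_k$. Then there is $c_0<1$ such that for every $\eta>0$ there is an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}cL$, with $c\le c_0$, satisfying:*

1. *for some $j$, the pair $(X,\Delta_j+D)$ is klt at $x_j$;*
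2. *for every $k$, the pair $(X,(\Delta_k+D)\cdot\mathfrak m_{x_k}^{\eta})$ is not klt at $x_k$.*

### Credit for ideas

We minimize an exponential sum of vanishing orders, and exclude positive-dimensional centers by a Brunn–Minkowski count. As I recall it, this is the strategy of [OAI], and I claim no novelty for it. No result of [OAI] is used.

Exponential functionals and bases adapted to two filtrations come from K-stability [BLXZ, AZ]. Moving to a general point of a center comes from [AS]. Lemma 3.1 uses the summation formula as in [XZ], and Lemma 3.3 is modelled on [BL]. Lemma 5.2 is a form of Kawamata's parabolic basis (see also [SZ]). The induction in §6 is that of [PS].

The new steps are the simultaneous minimization for several boundaries and points, and the removal of a divisor at infinity, which yields the constant $n$ in place of $n+1$.

## 2. Preliminaries

**Valuations.** A *valuation* is a quasi-monomial valuation of the function field of $X$, possibly trivial. We regard its center as a closed subvariety and write $A(v)$ for its log discrepancy. We have $v(\mathcal J(\mathfrak b^c))\ge c\,v(\mathfrak b)-A(v)$.

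Given a log resolution of some divisors, $v$ has a *retraction* that is monomial on this resolution. The retraction has the same values on those divisors, no larger log discrepancy, and a center containing that of $v$. See [JM].

**Multiplier ideals.** We use their basic theory [La, Chapter 9], including subadditivity, and the following facts.

* **(F1)** The summation formula [Ta], [JoM, Corollary 2]:
$$\mathcal J\big(\Delta\cdot(\textstyle\sum_i\mathfrak a_i)^c\big)=\sum_{c_i\ge0,\ \sum c_i=c}\mathcal J\big(\Delta\cdot\prod_i\mathfrak a_i^{c_i}\big).$$
* **(F2)** Let $(D_1,\dots,D_N,z)$ vary in an algebraic family of effective divisors and points. For fixed rational $p_i\ge0$, the condition that $(X,\Delta+\sum p_iD_i)$ be lc at $z$ is Zariski open [DK]. The set of $p$ satisfying it is a rational polyhedron, and only finitely many polyhedra occur in the family. The last assertion follows by taking simultaneous log resolutions over a stratification of the base.
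* **(F3)** Let $H_0$ be very ample, $\mathfrak b\otimes\mathcal O(B)$ globally generated, and $Q$ Cartier with $Q-D-cB$ nef and big. Then $\mathcal J(D\cdot\mathfrak b^c)\otimes\mathcal O(K_X+nH_0+Q)$ is globally generated, by Nadel vanishing and Castelnuovo–Mumford regularity.

**Norms.** A *norm* on a finite-dimensional vector space is a function of the form
$$\chi\big(\textstyle\sum c_is_i\big)=\min\{\lambda_i:c_i\ne0\},$$
where $\mathbf s=(s_i)$ is a basis and $\boldsymbol\lambda=(\lambda_i)$ is a real vector. Such a basis is called *adapted* to $\chi$. Equivalently, it lifts a homogeneous basis of $\bigoplus_\lambda\mathrm{gr}^\lambda_\chi$, where $\mathrm{gr}^\lambda_\chi=\{\chi\ge\lambda\}/\{\chi>\lambda\}$.

Valuations restrict to norms. Any two norms have a common adapted basis, which is also adapted to their minimum. Put
$$\Phi(\chi)=\sum_ie^{-\lambda_i}=\int_{\mathbb R}e^{-\lambda}\operatorname{codim}\{\chi\ge\lambda\}\,d\lambda.\tag{2.1}$$

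**The divisor $G$.** Assume $(*)$. Fix a very ample $H_0$ and a divisor $H_1\in|K_X+(n+2)H_0|$ avoiding $\Xi$. By (F3), the sum of $H_1$ and any nef Cartier divisor is very ample.

By Nakamaye's theorem [La, 10.3.5], the augmented base locus of $L$ is the union of the positive-dimensional $Z$ with $L^{\dim Z}\cdot Z=0$. It therefore misses $\Xi$. So there are an integer $b>0$ and an effective divisor $E$ avoiding $\Xi$ with
$$G:=H_1+E\sim bL.$$
Put
$$\ell=bn,\qquad t=\frac{n+1}{\ell},\qquad V_a=H^0(X,aG)\subset\mathcal O(X\setminus G).$$
Then $G^n>|\Xi|\ell^n$ and $G^d\cdot Z\ge|\Xi\cap Z|\ell^d$. Also $1\in V_0\subset V_1\subset\cdots$ and $V_aV_{a'}\subset V_{a+a'}$. Since $H^0(aH_1)\subset V_a$, the space $V_a$ generates $a$-jets at each point of $X\setminus G$. We write $\Phi_a$ for $\Phi$ on $V_a$.

In the setting of Theorem E, put $A_k(v)=A(v)-v(\Delta_k)$. Let $X_k\subset X\setminus G$ be the open set where $(X,\Delta_k)$ is klt.

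There is a constant $C$ such that, for $0\ne s\in V_a$ and any $v$ whose center contains a point $x\in\Xi$,
$$v(s)\le A(v)\operatorname{mult}_xs\le CaA(v),\qquad\text{and}\quad A(v)\le CA_k(v)\ \text{ if }x=x_k.\tag{2.2}$$
The first inequality is $\operatorname{lct}_x(s)\ge1/\operatorname{mult}_xs$. The second follows by intersecting with $H_0^{n-1}$. The last holds because $(X,(1+\varepsilon)\Delta_k)$ is lc at $x_k$ for some $\varepsilon>0$.

## 3. Four lemmas

Fix $m\ge1$ and put $N=\dim V_m$. For $z\in X_k$, call a norm $\chi$ on $V_m$ *$(k,z)$-admissible* if
$$\chi\le \frac vm-\frac{A_k(v)}t$$
for some valuation $v$ whose center contains $z$.

For a basis $\mathbf s$ of $V_m$, let $P_k(\mathbf s,z)$ be the set of probability vectors $p\in\mathbb R^N$ such that
$$\Big(X,\ \Delta_k+\frac tm\sum_i p_i\operatorname{div}s_i\Big)\quad\text{is lc at }z.$$
This is a rational polytope. Some $s_i$ is a unit at $z$, so it contains a vector with all entries positive.

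**Lemma 3.1.** *The norm defined by $(\mathbf s,\boldsymbol\lambda)$ is $(k,z)$-admissible if and only if $\langle p,\boldsymbol\lambda\rangle\le0$ for all $p\in P_k(\mathbf s,z)$.*

*Proof.* "Only if" follows from the definition of log canonicity.

For the converse, take a log resolution of $\Delta_k$ and the $\operatorname{div}s_i$. Let $F$ run over the components of the resulting normal crossing divisor whose images contain $z$. By Farkas' lemma there are $c_F\ge0$ with
$$\lambda_i\le\frac{a_i}m-\frac ct,\qquad\text{where } a_i=\sum_Fc_F\operatorname{ord}_F(s_i),\quad c=\sum_Fc_FA_k(\operatorname{ord}_F).$$
It suffices to find $v$, monomial on the resolution and with center containing $z$, such that $v(s_i)\ge a_i$ and $A_k(v)\le c$. Monomial valuations with center containing $z$ and bounded $A_k$ form a compact set. So we may assume that the $c_F$ are rational.

If all $a_i$ vanish, take $v$ trivial. Otherwise let $\mathfrak a=(s_i^{h/a_i}:a_i>0)$, with $h$ sufficiently divisible. By (F1),
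$$\mathcal J(\Delta_k\cdot\mathfrak a^{c/h})=\sum_D\mathcal J(\Delta_k+D),$$
where $D$ runs over the divisors $\sum_{a_i>0}(b_i/a_i)\operatorname{div}s_i$ with $b_i\ge0$ and $\sum b_i=c$. Each such $D$ satisfies
$$\sum_F c_F\operatorname{ord}_FD=c=\sum_F c_FA_k(\operatorname{ord}_F),$$
so $(X,\Delta_k+D)$ is not klt at $z$. Hence $\mathcal J(\Delta_k\cdot\mathfrak a^{c/h})\subset\mathfrak m_z$.

Therefore some divisorial $v$ with center containing $z$ has $A_k(v)\le(c/h)v(\mathfrak a)$. Scale it so that $A_k(v)=c$. Then $v(s_i)\ge a_i$, and its retraction is the required valuation. ∎

**Lemma 3.2.** *(a) A projective subvariety of dimension $d$ and degree at least $\delta\in\mathbb N$ has Hilbert function at least $\delta(j-\delta)^d/d!$ in each degree $j\ge\delta$.*

*(b) If $Q$ is free and big on a smooth projective $n$-fold, then $h^0(jQ)\le Q^n\binom{j+n}n$ for $j\ge0$.*

*Proof.* (a) Take general linear forms $x_0,\dots,x_d,y$. Then $y/x_0$ has degree at least $\delta$ over $\mathbb C(x_1/x_0,\dots,x_d/x_0)$. So the monomials $y^ix^\beta$ of degree $j$ with $i<\delta$ are linearly independent on the subvariety.

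(b) For general $T\in|Q|$ we have $h^0(jQ)\le\sum_{i=0}^jh^0(T,iQ|_T)$. Apply induction on $n$ to the components of $T$. ∎

**Lemma 3.3.** *Fix $r$ and $C_1$. Let $v_1,\dots,v_r$ be valuations whose centers meet $\Xi$, with $A(v_k)\le C_1$, and let $|c_k|\le C_1$. Put*
$$\varphi_a=a^{-n}\,\Phi_a\big(\min_k(v_k/a+c_k)\big).$$
*Then $\varphi_a-\varphi_{a'}\to0$ as $a,a'\to\infty$, uniformly in the $v_k$ and $c_k$.*

*Proof.* For $y\in\mathbb R^r$ let $W_a(y)=\{s\in V_a:v_k(s)\ge ay_k\text{ for all }k\}$. Given $\varepsilon>0$, we show that for all large $a,a'$, uniformly in the data,
$$a'^{-n}\dim W_{a'}(y_1-\varepsilon,\dots,y_r-\varepsilon)\ge a^{-n}\dim W_a(y)-\varepsilon.\tag{3.1}$$
Since $a^{-n}\dim V_a$ converges, (2.1) then gives $\varphi_{a'}\le e^\varepsilon\varphi_a+2\varepsilon e^{C_1}$. The $\varphi_a$ are uniformly bounded, so the lemma follows by symmetry.

We may assume that $y_k\ge0$ and $W_a(y)\ne0$. Then $y$ is bounded, by (2.2). Let $\mathfrak b$ be the base ideal of $W_a(y)\subset H^0(aG)$. Fix a large integer $u$ and put
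$$\mathcal J=\mathcal J(\mathfrak b^{u/a}),\qquad U=H^0\big(\mathcal J\otimes\mathcal O(uG+H_1)\big)\subset V_{u+1}.$$
By (F3), $\mathcal J\otimes\mathcal O(uG+H_1-H_0)$ is globally generated. So on a log resolution of $\mathcal J$, the space $U$ generates its moving part $Q$ and defines a birational morphism. The image has degree $\delta=Q^n\le(u+1)^nG^n$.

Let $j=\lfloor a/u\rfloor$. Subadditivity gives $\mathfrak b\subset\mathcal J(\mathfrak b)\subset\mathcal J^j$. For large $a$, the divisor $jH_1-(a-ju)G$ is linearly equivalent to an effective one. Hence
$$\dim W_a(y)\le h^0(jQ)\le\delta\binom{j+n}n.$$

Let $j'=\lfloor a'/(u+1)\rfloor$. Products of $j'$ elements of $U$ lie in $V_{a'}$. By Lemma 3.2(a), they span a space of dimension at least $\delta(j'-\delta)^n/n!$. On this space $v_k\ge j'(uy_k-C_1)\ge a'(y_k-\varepsilon)$, provided that $u$ is large and $a'\gg u$.

The two normalized dimension bounds tend uniformly to $\delta/(n!u^n)$ and $\delta/(n!(u+1)^n)$. These differ by $O(1/u)$, which proves (3.1). ∎

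**Lemma 3.4.** *For $0<\ell'<\ell$ there is a constant $C'$, independent of $m$ and of the data below, with the following property.*

*Let $Z$ be a subvariety of dimension $d\ge1$ with $\nu=|\Xi\cap Z|\ge1$, and let $(z_1,\dots,z_\nu)\in Z^\nu$ be very general. Let $\mathcal E$ be a vector bundle on an open subset of $Z\setminus G$ containing the $z_j$. Let $K_0\subset\dots\subset K_m$ be finite-dimensional spaces of sections of $\mathcal E$ with $V_uK_a\subset K_{a+u}$ for $a+u\le m$. Put $\operatorname{ord}\xi=\min_j\operatorname{ord}_{z_j}\xi$.*

*Then $K_m$ has a basis $(\xi_i)$ with*
$$\sum_{a=0}^m\dim K_a\le\sum_i\Big(\frac{\operatorname{ord}\xi_i}{d\ell'}+C'\Big).$$

*Proof.* Fix an integer $h$ with $h\ell/(h+1)>\ell'$. The divisor $H_1+hG$ is very ample, its sections lie in $V_{h+1}$, and $Z$ has degree at least $\nu(h\ell)^d$ with respect to it. By Lemma 3.2(a) there is $u_0$, independent of $Z$, with
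$$\dim V_u|_Z\ge\nu(\ell'u)^d/d!\qquad(u\ge u_0).$$
Enlarge $u_0$ so that $V_{u_0}$ generates $n$-jets simultaneously at any $|\Xi|$ distinct points of $X\setminus G$.

Choose coordinates on $Z$ at each $z_j$. Order monomials by degree and then lexicographically, and call the lowest term *initial*. Let $S^j_u\subset\mathbb N^d$ be the set of initial exponents at $z_j$ of those nonzero $g\in V_u|_Z$ with $\operatorname{ord}_{z_j}g=\operatorname{ord}g$. Then
$$|S_u^j|=\sum_{c\ge0}\operatorname{rank}\big(\{g\in V_u|_Z:\operatorname{ord}g\ge c\}\to\mathfrak m_{Z,z_j}^c/\mathfrak m_{Z,z_j}^{c+1}\big).$$
Thus $\sum_j|S_u^j|\ge\dim V_u|_Z$. At a very general tuple these ranks take their generic values, which are independent of $j$ by symmetry. Therefore
$$|S_u^j|\ge(\ell'u)^d/d!\quad(u\ge u_0),\qquad S^j_{u_0}\supset\{0,1\}^d.$$

Trivialize $\mathcal E$ at each $z_j$. Index the Taylor terms of a section by triples $(\beta,j,\iota)$, consisting of an exponent, a point and a component. Order them by $|\beta|$, then $j$, then $\iota$, then lexicographically by $\beta$. The dimension of $K_a$ is the number of initial triples of its nonzero elements. Choose one $\xi_i$ for each initial triple of $K_m$.

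Fix $(j,\iota)$, and let $\Gamma_a$ be the set of $\beta$ such that $(\beta,j,\iota)$ is an initial triple of $K_a$. Then $\Gamma_a+S_u^j\subset\Gamma_{a+u}$. Put $R_a=(d!\,|\Gamma_a|)^{1/d}$. If $\Gamma_a\neq\emptyset$ and $u=m-a-u_0\ge u_0$, then
$$(\Gamma_a+[0,1]^d)+(S^j_u+[0,1]^d)\subset\Gamma_m+[0,1]^d.$$
The Brunn–Minkowski inequality gives $R_a+\ell'u\le R_m$. Hence
$$\sum_{a=0}^m|\Gamma_a|\le2u_0|\Gamma_m|+\frac1{d!}\int_0^{R_m/\ell'}(R_m-\ell'u)^d\,du=|\Gamma_m|\Big(2u_0+\frac{R_m}{(d+1)\ell'}\Big).$$

Among subsets of $\mathbb R^d_{\ge0}$ of volume $R_m^d/d!$, the simplex $\{\sum y_i\le R_m\}$ minimizes the integral of $\sum y_i$. Applied to $\Gamma_m+[0,1]^d$, this gives
$$\sum_{\beta\in\Gamma_m}\Big(|\beta|+\frac d2\Big)\ge\frac d{d+1}R_m|\Gamma_m|.$$
Combine the last two inequalities and sum over $(j,\iota)$. This proves the lemma with $C'=2u_0+1/(2\ell')$. ∎

## 4. Proof of Theorem E

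We let $m\to\infty$. Positive constants $c,C$, and those implicit in $O(\cdot)$, do not depend on $m$.

### Step 1. A minimizing norm

Call a norm on $V_m$ *feasible* if it is $(k,x_k)$-admissible for every $k$. The norm with $\boldsymbol\lambda=0$ is feasible.

For a fixed basis, the feasible $\boldsymbol\lambda$ form a polyhedral cone, by Lemma 3.1. The function $\sum e^{-\lambda_i}$ has compact sublevel sets on this cone, because $P_k$ contains a positive vector. By (F2), only finitely many cones occur. So some feasible $\chi$ minimizes $\Phi$, and $\Phi(\chi)\le N$.

Call $k$ *active* if no $\chi+\varepsilon$ with $\varepsilon>0$ is $(k,x_k)$-admissible. By Lemma 3.1, in every adapted basis, $\max_{P_k(\mathbf s,x_k)}\langle p,\boldsymbol\lambda\rangle$ is zero for active $k$ and negative for inactive $k$. By minimality, the set $S$ of active indices is nonempty.

For $k\in S$ choose a valuation $v_k$ witnessing admissibility, with center $Z_k\ni x_k$. Put
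$$\alpha_k=A_k(v_k)/t,\qquad\chi_k=v_k/m-\alpha_k.$$
Then
$$\chi=\min_{k\in S}\chi_k\quad\text{on }V_m.\tag{4.1}$$
Indeed, $\le$ holds by construction. If the two sides differed, we could take a common adapted basis and move the values of $\chi$ slightly towards those of the right side. This would preserve feasibility and decrease $\Phi$.

### Step 2. Uniform bounds

*For large $m$ and $k\in S$, we have $c\le\alpha_k\le C$, and $Z_k$ has bounded degree.*

If $\alpha_k>0$ and $\chi(s)\ge-\alpha_k/2$, then $v_k(s)\ge m\alpha_k/2$. By (2.2), $\operatorname{mult}_{x_k}s\ge cm$. Since $V_m$ generates $m$-jets, at least $cm^n$ of the $\lambda_i$ are less than $-\alpha_k/2$. Thus $cm^ne^{\alpha_k/2}\le N$, and $\alpha_k\le C$.

For the lower bound, put $\chi_0=\frac1m\min_{x\in\Xi}\operatorname{mult}_x-\frac nt$. Every $\varepsilon\chi_0$ with $\varepsilon>0$ is feasible, and the values of $\chi_0$ are bounded. Vanishing to order $j$ on $\Xi$ imposes at most $|\Xi|\binom{j+n-1}n$ conditions. So the mean of $\chi_0$ on an adapted basis is at least
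$$\frac n{n+1}\Big((G^n/|\Xi|)^{1/n}-\ell\Big)-o(1)\ge c.$$
For a small fixed $\varepsilon$ we obtain $\Phi(\chi)\le\Phi(\varepsilon\chi_0)\le(1-c)N$. On the other hand, $\chi\le\chi_k\le C\alpha_k$ on $V_m\setminus\{0\}$ by (2.2), so $\Phi(\chi)\ge Ne^{-C\alpha_k}$. Hence $\alpha_k\ge c$. In particular $Z_k\ne X$.

For the degree bound, take an adapted basis and a rational $p\in P_k(\mathbf s,x_k)$ with $\langle p,\boldsymbol\lambda\rangle=0$. Put
$$D_p=\frac tm\sum_i p_i(\operatorname{div}s_i+mG)\sim_{\mathbb Q}tG.$$
The pair $(X,\Delta_k+D_p)$ is lc at $x_k$. Since $\chi\le\chi_k$, we get $v_k(D_p)=A_k(v_k)$. For $0<\varepsilon\ll\varepsilon'\ll1$, the ideal
$$\mathcal J\big((1-\varepsilon)(\Delta_k+D_p)\cdot\mathcal I_{Z_k}^{\varepsilon'}\big)$$
therefore has zero set $Z_k$ near $x_k$. By (F3), its twist by a fixed multiple of $H_1$ is globally generated. Bézout's theorem now bounds $\deg Z_k$.

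Consequently $Z_k$ is cut out set-theoretically by sections of a fixed multiple of $H_1$.

### Step 3. The indices of largest discrepancy

Pass to a subsequence of $m$ along which $S$ is constant and each $\alpha_k$ converges. Let $\alpha>0$ be the largest limit, and put $J=\{k\in S:\alpha_k\to\alpha\}$. Fix $\sigma>0$ such that $\alpha_k\le\alpha-\sigma$ for all $k\in S\setminus J$ and all large $m$.

Since $t\ell=n+1$ and $\alpha>0$, we can fix $\ell'<\ell$ with
$$\frac1{n+1}<\gamma':=\frac1{t\ell'}<\gamma:=\int_0^1\rho^ne^{(1-\rho)\alpha}\,d\rho.\tag{4.2}$$

Let $\mathcal C=\{Z_k:k\in J\}$ and $J_Z=\{k\in J:Z_k=Z\}$. Choose a very general tuple of points $z_{Z,x}\in Z$, indexed by $Z\in\mathcal C$ and $x\in\Xi\cap Z$. Put $z_k=z_{Z_k,x_k}$ for $k\in J$, and $z_k=x_k$ for all other $k$. The norm $\chi$ is $(k,z_k)$-admissible for every $k$.

**Claim.** *$\chi$ minimizes $\Phi$ among all norms that are $(k,z_k)$-admissible for every $k$.*

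The tuples with $z_k\in X_k$ for all $k$ form an irreducible variety $\mathcal T$. It contains the special tuple $z_{Z,x}=x$.

Fix rational numbers $\lambda_1\ge\dots\ge\lambda_N$ with $\sum e^{-\lambda_i}<\Phi(\chi)$. Each complete flag in $V_m$ defines a norm with these values. By Lemma 3.1, this norm is $(k,z_k)$-admissible exactly when no rational $p$ with $\langle p,\boldsymbol\lambda\rangle>0$ lies in $P_k(\mathbf s,z_k)$. By (F2), this is a closed condition on the basis and the tuple, hence on the flag and the tuple.

The flag variety is proper. So the tuples for which some flag satisfies all $r$ conditions form a closed subset of $\mathcal T$. It misses the special tuple, by minimality of $\chi$. A very general tuple avoids these countably many proper closed subsets. The claim follows, since the values of an admissible norm can be lowered slightly to rational numbers.

### Step 4. A basis and Lagrange multipliers

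For $k\in S$, let $\mathcal E_k^\lambda$ be the quotient of the valuation ideal sheaves $\{\chi_k\ge\lambda\}\supset\{\chi_k>\lambda\}$ on $X\setminus G$. It is a torsion-free coherent sheaf on $Z_k\setminus G$, possibly zero. By (4.1),
$$\mathrm{gr}^\lambda_\chi V_a\subset\bigoplus_{k\in S}H^0(\mathcal E^\lambda_k)\qquad(a\le m).$$
For $T\subset S$, let $K_a^\lambda(T)\subset\mathrm{gr}^\lambda_\chi V_a$ consist of the elements whose components outside $T$ vanish. Then $V_uK^\lambda_a(T)\subset K^\lambda_{a+u}(T)$. Put
$$\kappa_a(T)=\sum_\lambda e^{-\lambda}\dim K^\lambda_a(T)\le\Phi(\chi)=O(m^n).$$

For each $\lambda$, the sum of $K_m^\lambda(S\setminus J)$ and the $K^\lambda_m(J_Z)$, $Z\in\mathcal C$, is direct. Choose bases $(\xi_i)$ of these spaces, and weights $w_i\ge0$, as follows.

* If $Z$ is a point, take a basis of $K^\lambda_m(J_Z)$ compatible with the subspaces $K^\lambda_a(J_Z)$. Let $m-w_i$ be the least $a$ with $\xi_i\in K_a^\lambda(J_Z)$.
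* If $\dim Z=d\ge1$, apply Lemma 3.4 to the spaces $K_a^\lambda(J_Z)$ at the points $z_{Z,x}$. The sheaf $\bigoplus_{k\in J_Z}\mathcal E_k^\lambda$ is locally free at these very general points. Put $w_i=\operatorname{ord}\xi_i/(d\ell')$.
* Take any basis of $K^\lambda_m(S\setminus J)$, and complete everything to a basis of $\mathrm{gr}^\lambda_\chi V_m$. Give these remaining vectors weight $0$.

Lift the $\xi_i$ to an adapted basis $\mathbf s$ of $V_m$, with values $\boldsymbol\lambda$. In the first case take $s_i\in V_{m-w_i}$. Let $I_Z$ index the basis vectors of the $K^\lambda_m(J_Z)$, and let $I''$ index those of the $K^\lambda_m(S\setminus J)$. By construction,
$$\sum_{Z\in\mathcal C}\sum_{a=0}^m\kappa_a(J_Z)\le\sum_ie^{-\lambda_i}w_i+O(m^n).\tag{4.3}$$

By the Claim, $\boldsymbol\lambda$ minimizes $\sum e^{-\lambda_i}$ subject to $\langle p,\boldsymbol\lambda\rangle\le0$ for the vertices $p$ of all the $P_k(\mathbf s,z_k)$. The constraints from inactive $k$ are strict. Lagrange multipliers therefore give
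$$e^{-\lambda_i}=\sum_{k\in S}\theta_k\,p^k_i,\qquad\theta_k\ge0,\quad p^k\in P_k(\mathbf s,z_k),\quad\langle p^k,\boldsymbol\lambda\rangle=0.\tag{4.4}$$
Here and below, terms with $\theta_k=0$ are omitted.

Log canonicity at $z_k\in Z_k$ gives $0=\langle p^k,\boldsymbol\lambda\rangle\le\sum_ip_i^k\chi_k(s_i)\le0$. Hence
$$\chi_k(s_i)=\lambda_i\quad\text{whenever }p^k_i>0.\tag{4.5}$$
In particular, for $k\in J_Z$, the vector $p^k$ vanishes on $I''$ and on every $I_{Z'}$ with $Z'\ne Z$.

Put $\theta=\sum_{k\in J}\theta_k$. We claim that
$$\theta\ge cm^n.\tag{4.6}$$
By (4.5), an index $i$ with $\lambda_i<-\alpha+\sigma$ is not in the support of $p^k$ for any $k\in S\setminus J$. Now fix $k\in J$. For large $m$, the inequality $\chi(s)\ge-\alpha+\sigma$ forces $v_k(s)\ge m\sigma/2$, and so $\operatorname{mult}_{x_k}s\ge cm$. There are thus at least $cm^n$ indices with $\lambda_i<-\alpha+\sigma$. Summing (4.4) over them gives (4.6).

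### Step 5. The weights are large on average

We prove that
$$\sum_{k\in J}\theta_k\langle p^k,w\rangle\ge(\gamma-o(1))\,m\theta.\tag{4.7}$$

Fix $\rho\in(0,1)$. Put $a=\lceil\rho m\rceil$ and $\varepsilon=(1-\rho)\sigma$. For two norms $\psi',\psi''$ define
$$\Psi(\psi',\psi'')=\frac{\Phi(\min(\psi',\psi''+\varepsilon))-\Phi(\min(\psi',\psi'')+\varepsilon)}{1-e^{-\varepsilon}},$$
where $\psi''=+\infty$ is allowed. If $y_i',y_i''$ are their values on a common adapted basis, a termwise check gives
$$\sum_{y_i'\le y_i''}e^{-y_i'}\le\Psi(\psi',\psi'')\le\sum_{y'_i<y''_i+\varepsilon}e^{-y_i'}.\tag{4.8}$$

On $V_a$ put $\psi_k=\rho(v_k/a-\alpha_k)-(1-\rho)\alpha$. Let $\chi'$ and $\psi'$ be the minima of the $\chi_k$ and the $\psi_k$ over $J$. Let $\chi''$ and $\psi''$ be the minima over $S\setminus J$. We have
$$\chi_k-\psi_k=\Big(\frac1m-\frac\rho a\Big)v_k+(1-\rho)(\alpha-\alpha_k).$$
So on $V_a\setminus\{0\}$ we have $\chi''\ge\psi''+\varepsilon$, and $\chi'-\psi'\to0$ uniformly by (2.2). Moreover,
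$$K^\lambda_a(J)=\mathrm{gr}^\lambda_{\chi'}\{s\in V_a:\chi''(s)>\lambda\},$$
and this space can only shrink when $\chi''$ is replaced by $\psi''+\varepsilon$. Using (4.8), and then Lemma 3.3 for the valuations $\rho v_k$, we obtain
$$\begin{aligned}\kappa_a(J)&\ge\Psi_a(\chi',\psi'')=\Psi_a(\psi',\psi'')+o(m^n)\\&=\rho^ne^{(1-\rho)\alpha}\,\Psi_m(\rho\chi',\rho\chi'')+o(m^n).\end{aligned}$$
By (4.8), (4.4) and Jensen's inequality,
$$\begin{aligned}\Psi_m(\rho\chi',\rho\chi'')&\ge\sum_\lambda e^{-\rho\lambda}\big(\dim\mathrm{gr}^\lambda_\chi V_m-\dim K^\lambda_m(S\setminus J)\big)=\sum_{i\notin I''}e^{-\rho\lambda_i}\\&\ge\sum_{k\in J}\theta_k\sum_ip^k_ie^{(1-\rho)\lambda_i}\ge\theta.\end{aligned}$$
With (4.6), this gives $\liminf\kappa_{\lceil\rho m\rceil}(J)/\theta\ge\rho^ne^{(1-\rho)\alpha}$. Fatou's lemma yields
$$\sum_{a=1}^m\kappa_a(J)\ge(\gamma-o(1))\,m\theta.\tag{4.9}$$

Next we separate the centers. List $\mathcal C$ as $Z^1,\dots,Z^h$ in order of nonincreasing dimension, and put $T_j=J_{Z^j}\cup\dots\cup J_{Z^h}$. By Step 2, there is $u$, independent of $m$, and there are $g_j\in V_u$ vanishing on $Z^{j+1},\dots,Z^h$ but not identically on $Z^j$.

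Multiplication by $g_j$ maps $K^\lambda_a(T_j)$ to $K^\lambda_{a+u}(J_{Z^j})$. By torsion-freeness, its kernel is $K^\lambda_a(T_{j+1})$. Hence
$$\kappa_a(J)\le\sum_{Z\in\mathcal C}\kappa_{a+u}(J_Z)\qquad(a\le m-u).$$
The remaining $u$ values of $a$ contribute $O(m^n)$. So (4.3) gives
$$\sum_{a=1}^m\kappa_a(J)\le\sum_ie^{-\lambda_i}w_i+O(m^n)=\sum_{k\in J}\theta_k\langle p^k,w\rangle+O(m^n).$$
The equality holds because, by (4.5), $p^k$ vanishes on every $I_Z$ when $k\notin J$. Together with (4.6) and (4.9), this proves (4.7).

### Step 6. Positive-dimensional centers have small weight

*If $k\in J$, $\theta_k>0$ and $d=\dim Z_k\ge1$, then $\langle p^k,w\rangle\le\gamma'm$.*

Write $v=v_k$, $Z=Z_k$ and $z=z_k$. The valuation $v$ is monomial along a stratum $W$ of a normal crossing divisor on a smooth model of $X$, where the divisor contains the exceptional locus. The stratum $W$ dominates $Z$. Since $z$ is general, there is a point $y\in W$ over $z$ at which $W\to Z$ is smooth, and which lies only on the components containing $W$.

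Let $\zeta_1,\dots,\zeta_d\in\mathfrak m_z$ restrict to coordinates on $Z$. Together with equations of the components containing $W$, they form part of a coordinate system at $y$. Let $v_\varepsilon$ be the monomial valuation that keeps the weights of $v$ and gives each $\zeta_j$ weight $\varepsilon$. For small $\varepsilon>0$,
$$v_\varepsilon\ge v\ \text{ on }\mathcal O_{X,z},\qquad v_\varepsilon(\mathfrak m_z)\ge\varepsilon,\qquad A_k(v_\varepsilon)\le A_k(v)+d\varepsilon.$$

Let $i\in I_Z$ with $p_i^k>0$, and put $o_i=\operatorname{ord}\xi_i$. The class of $s_i$ in $\mathcal E_k^{\lambda_i}$ vanishes to order at least $o_i$ at $z$. By (4.5), this means that in $\mathcal O_{X,z}$,
$$s_i\in\mathfrak m_z^{o_i}\,\{v\ge v(s_i)\}+\{v>v(s_i)\}.$$
Thus $v_\varepsilon(s_i)\ge v(s_i)+\varepsilon o_i$ for small $\varepsilon$.

Log canonicity at $z$ gives $\frac tm\sum_i p_i^kv_\varepsilon(s_i)\le A_k(v_\varepsilon)$, while $\frac tm\sum_i p^k_iv(s_i)=A_k(v)$. Subtracting, we get $\frac tm\sum_{i\in I_Z}p^k_io_i\le d$. That is, $\langle p^k,w\rangle\le m/(t\ell')=\gamma'm$.

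### Step 7. The divisor

Fix a large $m$ in the subsequence. By (4.2) and (4.7), some $j\in J$ has $\theta_j>0$ and $\langle p^j,w\rangle>\gamma'm$. By Step 6, $Z_j=\{x_j\}$. Put
$$D_0=\frac tm\sum_{p^j_i>0}p^j_i\big(\operatorname{div}s_i+(m-w_i)G\big).$$
Each term is effective, because $s_i\in V_{m-w_i}$ on the support of $p^j$. We have $D_0\sim_{\mathbb R}c_0L$, where
$$c_0=bt\Big(1-\frac{\langle p^j,w\rangle}m\Big)<\frac{n+1}n\Big(1-\frac1{n+1}\Big)=1.$$
The pair $(X,\Delta_j+D_0)$ is lc at $x_j$. Now consider any $k$.

If $k$ is inactive, then $p^j\notin P_k(\mathbf s,x_k)$, since $\langle p^j,\boldsymbol\lambda\rangle=0$. So $(X,\Delta_k+D_0)$ is not lc at $x_k$.

If $k\in S$, then
$$\frac{v_k(D_0)-A_k(v_k)}t=\sum_ip_i^j\chi_k(s_i)\ge\langle p^j,\boldsymbol\lambda\rangle=0.$$
Since $\langle p^j,w\rangle>0$, the support of $p^j$ meets $I_{\{x_j\}}$. So the inequality is strict unless $k\in J_{\{x_j\}}$. In that remaining case, the center of $v_k$ is the point $x_k$.

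Thus, for every $k$ and every $\eta>0$, the pair $(X,(\Delta_k+D_0)\cdot\mathfrak m_{x_k}^\eta)$ is not lc at $x_k$. Given $\eta$, replace the nonzero $p^j_i$ in $D_0$ by slightly smaller rational numbers. The resulting divisor $D$ still satisfies (2). It also satisfies (1), because $D\le(1-\varepsilon)D_0$ for some $\varepsilon>0$. ∎

## 5. Proof of Theorem A

Let $\Delta$ be any effective $\mathbb Q$-divisor on $Y$, and let $M\sim_{\mathbb Q}K_Y+\Delta+f^*L$ be Cartier. For an effective $\mathbb Q$-divisor $D$ on $X$, put
$$\mathcal F(D)=R^qf_*\big(\mathcal O_Y(M)\otimes\mathcal J(\Delta+f^*D)\big).$$
We use two theorems of Kollár.

* **(F4)** For any $\mathbb Q$-divisor $L$, the sheaf $\mathcal F(D)$ is torsion-free. Its higher cohomology vanishes if $L-D$ is nef and big. This is [Ko2, Theorem 2.16] on a log resolution, combined with local vanishing. In particular $\mathcal F(D')\subset\mathcal F(D)$ for $D'\ge D$.
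* **(F5)** Suppose that $f$ is smooth over $U\setminus B$, with $B$ normal crossing, and that $R^{q+\dim Y-n}f_*\mathbb C$ has unipotent monodromies around $B$. Then $R^qf_*\omega_{Y/X}|_U$ is the canonical extension of a Hodge bundle [Ko1, II, Theorem 2.6]. So it is locally free. After resolving the total space, it commutes with generically finite base changes to smooth varieties on which the preimage of $B$ is normal crossing [Ka, Lemma 2.1].

**Lemma 5.1.** *In the setting of Theorem E, there are effective $\mathbb Q$-divisors $D\le D^+$ such that:*

1. *$(X,\Delta_j+D)$ is klt at $x_j$ for some $j$;*
2. *no $(X,\Delta_k+D^+)$ is klt at $x_k$;*
3. *for any germs $s_x\in\mathcal F(D)_x$, $x\in\Xi$, there is $s\in H^0(\mathcal F(0))$ with $s-s_x\in\mathcal F(D^+)_x$ for all $x\in\Xi$.*

*Proof.* Choose $u$ such that $\mathcal I_\Xi(uH_1)$ is globally generated. Choose a rational $\eta\in(0,1)$ with $c_0+\eta ub<1$. Let $D$ be $\eta uE$ plus the divisor given by Theorem E. Let $D^+=D+\eta T$, with $T\in|\mathcal I_\Xi(uH_1)|$ general. Then (1) and (2) hold.

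By Bertini's theorem, $\mathcal F(D)/\mathcal F(D^+)$ is supported on $\Xi$. The divisor $L-D^+$ is $\mathbb Q$-linearly equivalent to a positive multiple of $L$. So $H^1(\mathcal F(D^+))=0$ by (F4), which gives (3). ∎

**Lemma 5.2.** *In the setting of Theorem A, let $x\in\Xi$. There are finitely many $e_k\in\mathcal F(0)_x$ and effective $\mathbb Q$-divisors $\Delta_k$ on $X$, klt at $x$, such that*
$$\mathcal F(D)_x=\sum_k\mathcal J(\Delta_k+D)_x\,e_k\qquad\text{for all }D\ge0.$$

*Proof.* We allow disconnected total spaces. Recall that $\omega\otimes\mathcal J(D)$ consists of the top forms that are locally square integrable against the weight defined by $D$.

*Reduction to $\omega_Y$.* Put $\Delta^+=\Delta+f^*G/b$, which equals $\Delta$ over a neighbourhood of $x$. Choose $r\ge2$ with $r(M-K_Y)\sim r\Delta^+$. Let $\tau:\tilde Y\to Y$ be the functorial resolution of the associated normalized cyclic cover.

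By the integrability description, $\mathcal O(M)\otimes\mathcal J(\Delta^++f^*D)$ is an eigensheaf of $\tau_*(\omega_{\tilde Y}\otimes\mathcal J(\tau^*f^*D))$. The higher direct images under $\tau$ vanish, since they are torsion-free by (F4).

Shrink $U$ to avoid $G$. Over $U\setminus B$, the pair $(Y,\Delta)$ is étale-locally on $Y$ a product with the base. Functorial resolution commutes with smooth morphisms, so $\tilde Y$ is smooth over $U\setminus B$.

The assertion passes to direct summands. So it suffices to prove it for $\mathcal F(D)=R^qf_*(\omega_Y\otimes\mathcal J(f^*D))$.

*Base change.* Let $\pi:X'\to X$ be generically finite and Galois with group $\Gamma$, with $X'$ smooth and projective. Let $Y'$ be the functorial resolution of the union of the components of $Y\times_XX'$ that dominate $X'$. Define $\mathcal F'$ using $Y'\to X'$. Then
$$\mathcal F(D)=\big(\pi_*\mathcal F'(\pi^*D)\big)^\Gamma.\tag{5.1}$$
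Indeed, the invariant square-integrable forms on $Y'$ are those on $Y$. The higher direct images under $Y'\to Y$ vanish as above. Also $R^i\pi_*\mathcal F'(\pi^*D)=0$ for $i>0$ and every $q$, by (F4) applied after twisting with the pullback of a sufficiently ample divisor. The Leray spectral sequences give (5.1).

*The unipotent case.* Suppose that the monodromies are unipotent. Choose $\pi$ so that $\pi^*D$ is Cartier and the preimage of $B$ is normal crossing. By (F5), (5.1) and the projection formula, over $U$ we have
$$\mathcal F(D)=R^qf_*\omega_{Y/X}\otimes\big(\pi_*\omega_{X'}(-\pi^*D)\big)^\Gamma=\mathcal J(D)\,\mathcal F(0).\tag{5.2}$$

*The general case.* Shrink $U$ so that $B=\sum_{i=1}^hB_i$, where $B_i=\{z_i=0\}$ and the $z_i$ are part of a coordinate system at $x$. The monodromies are quasi-unipotent. Take $\pi$ to be given over $U$ by $y_i^r=z_i$, with $r$ chosen to make them unipotent.

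There is a single point $x'$ over $x$. The free module $\mathcal F'(0)_{x'}$ has a basis of $\Gamma$-eigenvectors $e'_k$. For each $k$ there is a unique $\beta(k)\in\{0,\dots,r-1\}^h$ such that $e_k=y^{\beta(k)}e_k'$ is invariant. By (5.1), and by (5.2) on $X'$,
$$\mathcal F(D)_x=\bigoplus_k\{g\in\mathcal O_{X,x}:g\,y^{\beta(k)}\in\mathcal J(\pi^*D)_{x'}\}\,e_k.$$
Changing variables in the integrability condition identifies the $k$-th ideal with $\mathcal J(\Delta_k+D)_x$, where
$$\Delta_k=\sum_i\Big(1-\frac{\beta(k)_i+1}r\Big)\overline{B_i}.$$
The coefficients lie in $[0,1)$, so $(X,\Delta_k)$ is klt at $x$. ∎

*Proof of Theorem A.* Here $\mathcal F(0)=R^qf_*\mathcal O_Y(M)$. Suppose that a nonzero linear form $\phi$ on $\bigoplus_{x\in\Xi}\mathcal F(0)\otimes\mathbb C(x)$ kills all global sections.

Apply Lemma 5.2 at each point of $\Xi$. List the generators $e_k$ with $\phi(e_k)\ne0$, together with their points $x_k$ and boundaries $\Delta_k$. The list is nonempty. Apply Lemma 5.1 to it.

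By (2), $\phi$ kills $\mathcal F(D^+)_x$ for every $x\in\Xi$. By (1), $e_j\in\mathcal F(D)_{x_j}$. Apply (3) to the germ $e_j$ at $x_j$ and to zero at the other points. We get a global section $s$ with $\phi(s)=\phi(e_j)\ne0$, a contradiction. ∎

## 6. Proof of Theorem C

Put $\mathcal G_l=f_*\omega_Y^{\otimes k}\otimes\mathcal O(lH)$. This sheaf is globally generated for $l\gg0$. We assume the theorem for $l+1$, where $l\ge k(n+1)$, and prove it for $l$.

Let $s$ run through a basis of $H^0(\mathcal G_{l+1})$. Put
$$\Delta=\tfrac{k-1}k\operatorname{div}_Ys,\qquad M=kK_Y+lf^*H,\qquad L=\big(\tfrac{l+1}k-1\big)H.$$
Then $M\sim_{\mathbb Q}K_Y+\Delta+f^*L$. Since $\frac{l+1}k-1>n$, condition $(*)$ holds for every one-point set. Use the notation of §5 with $q=0$, and let $h$ be a local generator of $\mathcal O(H)$. Since $\mathcal J(\Delta)\supset\mathcal O(-\operatorname{div}s)$, we have $s/h\in\mathcal F(0)\subset\mathcal G_l$.

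*Codimension one.* After a log resolution of $\Delta$, the sheaf $\mathcal F(0)$ has the form treated in Theorem A. By generic smoothness, the resolved pair is good outside the singular locus of some reduced divisor on $X$. So $\mathcal F(0)$ is generated outside codimension two. By induction, the sections $s/h$ generate $\mathcal G_l$ outside codimension two. Hence global sections do too.

*Regular values.* Let $x$ be a regular value. Apply Lemma 5.1 with $\Xi=\{x\}$ and the single boundary $\Delta_1=0$. Multiplier ideals commute with smooth pullback, so near the fibre $Y_x$,
$$\mathcal J(\Delta+f^*D)\supset\mathcal J(\operatorname{div}s+f^*D)=\mathcal O(-\operatorname{div}s),\qquad\mathcal J(\Delta+f^*D^+)\subset\mathfrak m_x\mathcal O_Y.$$
By Lemma 5.1(3), some global section of $\mathcal G_l$ has the same restriction to $Y_x$ as $s/h$.

Plurigenera are constant in smooth projective families [Si], so $\mathcal G_l\otimes\mathbb C(x)\cong H^0(Y_x,\omega_{Y_x}^{\otimes k})$. By induction, the restrictions of the $s/h$ span this space. So $\mathcal G_l$ is generated at $x$. ∎

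## 7. Proof of Theorem D

It suffices to treat $n=2$ and then take products with $\mathbb P^{n-2}$. We start from Miranda's surfaces [La, Example 5.2.1].

Put $\mu=l+1$. Let $C_0$ be the plane curve $z\,g_\mu(x,y)+g_{\mu+1}(x,y)=0$, where $g_i$ is a general form of degree $i$. It is rational, and its only singularity is an ordinary $\mu$-fold point.

Non-integral curves of degree $\mu+1\ge3$ have codimension at least two. So a general pencil containing $C_0$ has only integral members. Blow up its $(\mu+1)^2$ base points to obtain $X\to\mathbb P^1$. Let $F$ be the class of a fibre, and let $S$ be one exceptional curve, which is a section. By Nakai's criterion $H=2F+S$ is ample, and $H\cdot F=1$.

Let $\pi:X'\to X$ be the blow-up of the $\mu$-fold point $x$, with exceptional curve $E$. The strict transform $C\sim\pi^*F-\mu E$ of $C_0$ is a smooth rational curve meeting $E$ in $\mu$ distinct points. Put
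$$A=\pi^*(aF+(\mu+1)S)-E.$$
Then $A\cdot C=A\cdot E=1$, and $A$ is positive on the other fibres. So $A$ is ample for $a\gg0$.

For $r\gg0$ take a general $T\in|rA+C|$, so that $r(C+A)\sim(r-1)C+T$. Let $\tau:Y\to X'$ be an equivariant resolution of the associated cyclic cover, and put $f=\pi\tau$. The pair $(X',\frac{r-1}rC+\frac1rT)$ is klt, so $\mathcal O(K_{X'}+C+A)$ is an eigensheaf of $\tau_*\omega_Y$. Put
$$M=K_{X'}+C+A+l\pi^*H.$$
Then $\pi_*\mathcal O(M)$ is a direct summand of $f_*\omega_Y\otimes\mathcal O(lH)$, and
$$M\cdot E=-1+\mu+1=\mu,\qquad M\cdot C=-2+1+l=l-1.$$

By the first equality, $\pi_*\mathcal O(M)$ is $\mathfrak m_x^\mu$ times a line bundle. Its fibre at $x$ is $H^0(E,\mathcal O_E(M))$, which surjects onto $H^0(\mathcal O_{E\cap C}(M))=\mathbb C^{l+1}$.

If $\pi_*\mathcal O(M)$ were generated at $x$, the map $H^0(X',M)\to\mathbb C^{l+1}$ would therefore be surjective. But this map factors through $H^0(C,\mathcal O_C(M))$, which has dimension $l$. So $f_*\omega_Y\otimes\mathcal O(lH)$ is not generated at $x$.

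To obtain connected fibres, let $R$ be a degree $r$ cyclic cover of $\mathbb P^1$ branched along a reduced divisor of degree $2r$. Every nontrivial character of $\mathbb Z/r$ occurs in $H^0(R,\omega_R)$. Let $Y_1$ be a resolution of $(Y\times R)/(\mathbb Z/r)$. Its general fibre over $X'$ is $R$. The direct image of $\omega_{Y_1}$ on $X'$ is $(\tau_*\omega_Y\otimes H^0(\omega_R))^{\mathbb Z/r}$, which again has $\mathcal O(K_{X'}+C+A)$ as a direct summand. The same argument applies to $Y_1\to X$. ∎

## References

* [AZ] H. Abban, Z. Zhuang, *K-stability of Fano varieties via admissible flags*, Forum Math. Pi 10 (2022).
* [AS] U. Angehrn, Y.-T. Siu, *Effective freeness and point separation for adjoint bundles*, Invent. Math. 122 (1995).
* [BL] H. Blum, Y. Liu, *Openness of uniform K-stability in families of $\mathbb Q$-Fano varieties*, Ann. Sci. ÉNS 55 (2022).
* [BLXZ] H. Blum, Y. Liu, C. Xu, Z. Zhuang, *The existence of the Kähler–Ricci soliton degeneration*, Forum Math. Pi 11 (2023).
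* [Da] K. Dao, *Fujita's very ampleness conjecture for $\mathbb P^{n-1}$-bundles over curves*, arXiv:2611.09532.
* [DK] J.-P. Demailly, J. Kollár, *Semi-continuity of complex singularity exponents and Kähler–Einstein metrics on Fano orbifolds*, Ann. Sci. ÉNS 34 (2001).
* [DM] Y. Dutta, T. Murayama, *Effective generation and twisted weak positivity of direct images*, arXiv:1712.08723.
* [Ha] J. Han, *A linear bound for Fujita's freeness conjecture*, arXiv:2609.01574.
* [Iw] M. Iwai, *On the global generation of direct images of pluri-adjoint line bundles*, arXiv:1712.06293.
* [JM] M. Jonsson, M. Mustață, *Valuations and asymptotic invariants for sequences of ideals*, Ann. Inst. Fourier 62 (2012).
* [JoM] S.-Y. Jow, E. Miller, *Multiplier ideals of sums via cellular resolutions*, arXiv:math/0703299.
* [Ka] Y. Kawamata, *On a relative version of Fujita's freeness conjecture*, arXiv:math/0011219.
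* [Ko1] J. Kollár, *Higher direct images of dualizing sheaves I, II*, Ann. of Math. 123, 124 (1986).
* [Ko2] J. Kollár, *Singularities of pairs*, Proc. Sympos. Pure Math. 62, Part 1 (1997).
* [La] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
* [OAI] OpenAI, *Fujita's freeness conjecture*, preprint, 2026.
* [PS] M. Popa, C. Schnell, *On direct images of pluricanonical bundles*, arXiv:1405.6125.
* [SZ] J. Shentu, C. Zhao, *$L^2$-Dolbeault resolution of the lowest Hodge piece of a Hodge module*, arXiv:2104.04905.
* [Si] Y.-T. Siu, *Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type*, in Complex Geometry, Springer, 2002.
* [Ta] S. Takagi, *Formulas for multiplier ideals on singular varieties*, arXiv:math/0410612.
* [XZ] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021).
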